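\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\def\ZZ{{\mathbf Z}}
\def\QQ{{\mathbf Q}}
\def\RR{{\mathbf R}}
\def\AAA{{\mathbf A}}
\def\cO{\mathcal{O}}
\def\cF{\mathcal{F}}
\def\cR{\mathcal{R}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cont}{Cont}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\trdeg}{trdeg}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem*{known}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

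\begin{document}
\title[Contact loci and monomial valuations]{Contact loci and monomial valuations in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Zhu showed that on a smooth variety over a perfect field, the codimension of an irreducible cylinder of arcs is bounded below by the log discrepancy of a divisorial valuation. We show, in every dimension and characteristic, that this valuation can be replaced by one in a fixed finite union of monomial cones. The replacement preserves the orders along finitely many given subschemes and does not increase the log discrepancy. The statement about valuations holds on all normal pairs, with no effectivity or log canonicity assumption. It yields a piecewise linear formula for the codimensions of simultaneous contact loci of sufficiently divisible orders. We also deduce that the dimensions of the jet schemes are eventually linear on residue classes. Resolution of singularities in positive characteristic is not used.
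\end{abstract}
\maketitle

\section*{Introduction}
Fix a perfect field $k$ and a smooth variety $X$ over $k$. We write $Y_m$ for the scheme of $m$--jets of a scheme $Y$, and $X_\infty$ for the space of arcs of $X$. A \emph{cylinder} is the preimage in $X_\infty$ of a constructible subset of some $X_m$, and its codimension is that of the subset. The basic example is the \emph{contact locus} $\cont^m(Y)$, made of the arcs whose order along a closed subscheme $Y\subset X$ is exactly $m$. The generic arc of an irreducible cylinder $C$ defines a valuation $\ord_C$ of $k(X)$.

A \emph{divisorial valuation} is a valuation $\nu=i\cdot\ord_E$, with $E$ a prime divisor over $X$ and $i$ a positive integer. Its log discrepancy is $a(\nu)=i\cdot(1+\ord_E(K_{-/X}))$. The following theorem is due to Musta\c{t}\u{a} \cite{Mus} and to Ein, Lazarsfeld and Musta\c{t}\u{a} \cite{ELM} in characteristic zero, and to Zhu in general.

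\begin{known}[{\cite[Theorems A and B]{Zhu}}]
If $C$ is an irreducible closed cylinder not dominating $X$, then $\ord_C$ is divisorial and $\codim C\geq a(\ord_C)$. Each divisorial valuation comes from such a cylinder with equality. For a closed subscheme $Y$,
$$\lct(X,Y)=\inf_C\frac{\codim C}{\ord_C(Y)}=\inf_{m\geq0}\frac{\codim(Y_m,X_m)}{m+1}.$$
\end{known}

In characteristic zero one knows much more. The codimensions of all contact loci are computed from the finitely many divisors on a log resolution \cite{ELM}. Zhu's theorem contains no finiteness statement of this kind, and our purpose is to prove one.

In positive characteristic, log resolutions are available up to dimension three \cite{CP}, and an explicit threshold formula for plane curves is given in \cite{Lee}. Ishii and Reguera \cite{IR} extended the jet formulas to singular varieties. Canton \cite{Can} defined log discrepancies of real valuations by means of Frobenius, and found real valuations computing thresholds. For recent announcements on resolution, see \cite{PS}, which concerns large characteristic, and \cite{Tia}. We use neither of them.

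To state the result, let $X$ be any normal variety and $\Delta$ a $\QQ$--divisor, with coefficients of any sign and size, such that $K_X+\Delta$ is $\QQ$--Cartier. Now $a(\nu)$ denotes the log discrepancy with respect to $(X,\Delta)$, extended homogeneously, and $c_X(\nu)$ denotes the center, a closed subvariety of $X$. Let $Y_1,\dots,Y_r$ be proper closed subschemes. Consider a birational morphism $X'\to X$, not necessarily proper, with $X'$ smooth, and a simple normal crossing divisor $E_1+\dots+E_l$ on $X'$ with $E_1\cap\dots\cap E_l$ nonempty and irreducible. The monomial valuations $v_u$ with weights $u\in\QQ_{\geq0}^l$ along the $E_i$ form a \emph{monomial cone} with \emph{edges} $E_i$. We call the cone \emph{adapted} if $a(v_u)$ and all $v_u(Y_j)$ are linear in $u$.

\begin{theoremalpha}\label{thmA}
For $(X,\Delta)$ and $Y_1,\dots,Y_r$ as above, there are a finite union $\Sigma$ of adapted cones and an integer $b>0$ with the following property. For every divisorial valuation $\nu$ over $X$, and every nonzero function $g$ regular at the generic point of $c_X(\nu)$, there is $v\in\Sigma$, with weights in $\frac1b\ZZ$, such that $c_X(v)\supseteq c_X(\nu)$ and
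$$v(Y_j)=\nu(Y_j)\ \text{ for all } j,\qquad v(g)\leq\nu(g),\qquad a(v)\leq a(\nu).$$
In particular, if $X$ is smooth, $\Delta=0$ and $\nu=\ord_C$, then $a(v)\leq\codim C$.
\end{theoremalpha}

Note that $\Sigma$ does not depend on $g$. For contact loci we obtain the following formula, in which an empty set has codimension and minimum $\infty$.

\begin{theoremalpha}\label{thmB}
Suppose that $X$ is smooth and $\Delta=0$. For all integers $m_1,\dots,m_r\geq0$,
$$\codim\bigcap_{j=1}^r\cont^{m_j}(Y_j)\ \geq\ \min\{a(v)\mid v\in\Sigma,\ v(Y_j)=m_j\text{ for all }j\}.$$
There is a positive integer such that equality holds whenever it divides all the $m_j$.
\end{theoremalpha}

The right hand side is piecewise linear, with finitely many rational pieces. Log canonical thresholds see only a part of this function. For instance, if $Y_1$ is the origin of $\AAA^2$ and $Y_2$ is a union of three lines through it, the function is $m_2-m_1$ on the cone $m_2\geq3m_1$. It decreases with $m_1$, so this piece is not detected by pairs with nonnegative coefficients.

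We prove Theorem \ref{thmA} by lowering a bound on the log discrepancy continuously, and following the valuations that are minimal under this bound. Their motion is governed by the same problem in one dimension less. They cannot become arbitrarily complicated, because of a uniform gap for log discrepancies in lower dimension. This scheme is modeled on the minimal model program with scaling \cite{BCHM} and on the induction in \cite{HMX}, although no result of those papers is needed. The use of Frobenius to lower degrees comes from \cite{BMS}. Studying one filtration on the graded ring of another is a technique from K-stability; see \cite{XZ}. The main external input is the local uniformization of Abhyankar valuations \cite{KK}.

Section 1 collects the facts on monomial valuations and log discrepancies. Section 2 treats filtrations compatible with Frobenius. The induction, followed by the proofs of Theorems \ref{thmA} and \ref{thmB}, occupies \S3. In \S4 we give the applications to thresholds and to jet schemes.

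\section{Introduction to monomial valuations and log discrepancies}
In characteristic zero, Theorem \ref{thmA} follows by retracting $\nu$ onto the cones of a log resolution; see \cite{JM}. Until the proof of that theorem is complete, we assume that $k$ has characteristic $p>0$, and we write $q=p^e$. An additive map $\phi$ from a ring to itself is \emph{$p^{-1}$--linear} if $\phi(x^py)=x\phi(y)$. Such a map extends uniquely to localizations.

\begin{definition}
A \emph{Cartier field of dimension $d$} is a triple $(K,L,\phi)$, where $k\subseteq L\subseteq K$ are fields, $K$ is finitely generated over $k$, $\trdeg(K/L)=d$, and $\phi\colon K\to K$ is nonzero and $p^{-1}$--linear. A \emph{valuation} means a real valuation of $K$ that is trivial on $L$; the trivial valuation is allowed. We put
$$A(v)=\frac1{p-1}\sup\{v(x)-p\,v(\phi(x))\mid \phi(x)\neq0\}\in\RR\cup\{\infty\}.$$
\end{definition}

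This is a variant of the definition in \cite{Can}. The map $\phi$ is surjective, and iteration gives
\begin{equation}\label{iterate}
v(x)-q\,v(\phi^e(x))\leq(q-1)A(v)\qquad\text{if }\phi^e(x)\neq0.
\end{equation}

A Krull valuation of $K/L$, of any rank, is \emph{Abhyankar} if its rational rank and the transcendence degree of its residue field over $L$ add up to $d$. This condition is the same over $L$ as over $k$. By Abhyankar's inequality, it passes to intermediate fields and to finite extensions. The basic examples are the \emph{Gauss valuations} of $L(y_1,\dots,y_d)$, for which the value of a polynomial is the least value of its monomials.

Let $B$ be a regular finitely generated $L$--algebra with fraction field $K$. Let $z_1,\dots,z_l\in B$ be such that any $j$ of them generate a prime ideal of height $j$ with regular quotient. We write $B_z=B[1/z_1\cdots z_l]$. Every nonzero $x\in B_z$ is a finite sum
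\begin{equation}\label{expansion}
x=\sum_\alpha c_\alpha z^\alpha,\qquad \alpha\in\ZZ^l,\quad c_\alpha\in B\setminus(z_1,\dots,z_l).
\end{equation}
Indeed, for $x\in B$ take the minimal exponents of its power series in the completed local ring at $(z_1,\dots,z_l)$. The ideal of $B$ generated by these monomials is contracted from that ring, since its associated primes are generated by subsets of the $z_i$.

For $u\in\RR^l_{\geq0}$, the formula $v_u(x)=\min_\alpha\langle\alpha,u\rangle$ defines an Abhyankar valuation, called \emph{monomial}. It is concave and piecewise linear in $u$ for $x\in B_z$. Suppose that a Krull valuation $\nu$ has center $(z_1,\dots,z_l)$ on $B$ and that the $\nu(z_i)$ are linearly independent over $\ZZ$. Then (\ref{expansion}) gives $\nu(x)=\min_\alpha\nu(z^\alpha)$. Hence the $\nu(z_i)$ form a basis of the value group, and the residue field of $\nu$ is that of its center.

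\begin{definition}
Let $\cF\subset K^\times$ be finite. We call $(B,z)$ a \emph{chart} for $\cF$, with \emph{cone} $\sigma=\{v_u\mid u\in\RR^l_{\geq0}\}$, if the following hold.
\begin{enumerate}
\item For each $f\in\cF$, either $f$ or $1/f$ is a unit of $B$ times a monomial in $z$.
\item There is a unit of $B$ times a Laurent monomial, denoted by $\theta$, such that $\phi(\theta)=1$ and $(p-1)A(v)=v(\theta)$ for all $v\in\sigma$.
\end{enumerate}
\end{definition}

Thus $A$ and the values of the elements of $\cF$ are linear on $\sigma$. If a valuation $v$ is nonnegative on $B$, its \emph{retraction} is $v'=v_u$ with $u_i=v(z_i)$. From (\ref{expansion}) and $(p-1)A(v)\geq v(\theta)$ we get
\begin{equation}\label{retract}
v'=v\text{ on }\cF,\qquad v'\leq v\text{ on }L[\cF],\qquad A(v')\leq A(v).
\end{equation}

\begin{lemma}\label{chart}
For every Abhyankar Krull valuation $\nu$ of $K/L$ and every $\cF$, there is a chart on which $\nu$ has center $(z_1,\dots,z_l)$, with the $\nu(z_i)$ linearly independent.
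\end{lemma}

\begin{proof}
Since $k$ is perfect, \cite[Theorem 1.1]{KK} gives the following. For any finite set of nonzero elements of the valuation ring, $\nu$ is centered at a smooth point of a model of $K/k$, of codimension equal to the rational rank $l$ of $\nu$, at which these elements are units times monomials in regular parameters $z_1,\dots,z_l$. We include in the set generators of $L/k$, and $l$ elements with independent values. Then the local ring contains $L$ and the $\nu(z_i)$ are independent. Spreading out, we obtain a pair $(B,z)$ as above.

Let $n=\trdeg(K/k)$, and lift a $p$--basis of the residue field to $s_1,\dots,s_{n-l}$. If $v$ is monomial with positive independent weights, then
$$v\Big(\sum_{0\leq\alpha_i,\beta_j<p}c_{\alpha\beta}^pz^\alpha s^\beta\Big)=\min v(c_{\alpha\beta}^pz^\alpha)\qquad(c_{\alpha\beta}\in K).$$
This is because different $\alpha$ give different classes in the value group modulo $p$, and the residues of the $s^\beta$ are independent over the $p$--th powers. As $[K:K^p]=p^n$, the $z^\alpha s^\beta$ form a basis of $K$ over $K^p$. Let $\psi$ send the displayed sum to $c_{00}$. Every nonzero $p^{-1}$--linear map of $K$ is obtained from $\psi$ by premultiplication, so $\phi(x)=\psi(x/\theta)$ for some $\theta\in K^\times$. Then $\phi(\theta)=1$ and
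\begin{equation}\label{tight}
v(x)-p\,v(\phi(x))\leq v(\theta)\qquad\text{whenever }\phi(x)\neq0.
\end{equation}

Apply the cited theorem again, to get $(B',z')$ with $B'\supseteq B$ in which $\theta$, the $z_i$ and the elements of $\cF$, or their inverses, are units times monomials. The matrix of exponents of $z$ in terms of $z'$ is nonsingular. So the monomial valuations of $(B',z')$ with positive independent weights are of the same kind on $(B,z)$, and they satisfy (\ref{tight}). By continuity, (\ref{tight}) holds on the whole cone of $(B',z')$. Equality holds for $x=\theta$, so $(B',z')$ is a chart.
\end{proof}

\begin{remark}\label{usual}
Let $L=k$, let $\omega$ be a nonzero rational form of top degree, and put $\phi(x)=\mathcal C(x\omega)/\omega$, where $\mathcal C$ is the Cartier operator. Then $A(\ord_E)=1+\ord_E(\omega)$ for every prime divisor $E$ on a normal model. To see this, use the notation of the last proof at the generic point of $E$, and write $\omega=h\omega_0$ with $\omega_0=d\log z_1\wedge d\log s_1\wedge\dots\wedge d\log s_{n-1}$. Then $\mathcal C(x\omega_0)=\psi(x)\omega_0$, whence $\theta=h^{p-1}$.
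\end{remark}

Let $w$ be an Abhyankar valuation. The graded ring $\gr_wK$ is a Laurent polynomial ring over the residue field. We denote its fraction field by $K_w$, and the initial form of $x\in K^\times$ by $\bar x$. The map $\phi$ induces a $p^{-1}$--linear map $\phi_w$ of $\gr_wK$, sending degree $c$ to degree $(c-(p-1)A(w))/p$. By Lemma \ref{chart}, $A(w)$ is finite and $\phi_w(\bar\theta)=1$. Hence $(K_w,L,\phi_w)$ is a Cartier field, with the same transcendence degrees as $K$. Its valuations serve as tangent directions at $w$.

\begin{lemma}\label{perturb}
Let $w$ be an Abhyankar valuation and $R\subset K$ a finitely generated $L$--algebra.
\begin{enumerate}
\item[(a)] The initial forms of the elements of $R$ lie in a finitely generated $L$--subalgebra of $K_w$.
\item[(b)] For each Abhyankar valuation $\xi$ of $K_w$, there are $s_0>0$ and Abhyankar valuations $w_s$ of $K$, for $0\leq s\leq s_0$, such that
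$$A(w_s)\leq A(w)+sA(\xi),\qquad w_s(x)\leq w(x)+s\,\xi(\bar x)\quad(0\neq x\in R).$$
For each fixed $x\in K^\times$, we have $w_s(x)=w(x)+s\,\xi(\bar x)$ when $s$ is small.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), apply Lemma \ref{chart} to $w$ and generators of $R$. By (\ref{expansion}), the initial forms lie in $(B/(z))[\bar z_1^{\pm1},\dots,\bar z_l^{\pm1}]$.

For (b), put $\nu(x)=(w(x),\xi(\bar x))\in\RR^2$, ordered lexicographically. This Krull valuation is composed of $w$ and the restriction of $\xi$ to the residue field of $w$, so it is Abhyankar. Apply Lemma \ref{chart} to $\nu$ and generators of $R$. Let $w_s$ have the weights $w(z_i)+s\,\xi(\bar z_i)$, which are positive for small $s>0$. The assertions on $w_s(x)$ follow from (\ref{expansion}), and $w_0=w$. Finally, $(p-1)A(w_s)=w(\theta)+s\,\xi(\bar\theta)$. Taking $s=0$ shows that $\phi_w(\bar\theta)=1$, so $\xi(\bar\theta)\leq(p-1)A(\xi)$.
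\end{proof}

\section{Order functions and filtered subrings}
Let $S$ be a ring of characteristic $p$ with a $p^{-1}$--linear map $\phi$. An ideal $I$ is \emph{stable} if $\phi(I)\subseteq I$. An \emph{order function} is a map $\eta\colon S\to\RR\cup\{\infty\}$ with $\eta(0)=\infty$, $\eta(1)=0$,
$$\eta(x-y)\geq\min\{\eta(x),\eta(y)\}\quad\text{and}\quad\eta(xy)\geq\eta(x)+\eta(y).$$
It is a \emph{semivaluation} if the last inequality is always an equality. For $a\in\RR$, it is \emph{$a$--stable} if $p\,\eta(\phi(x))\geq\eta(x)-(p-1)a$ for all $x$. In this case its \emph{kernel} $\{\eta=\infty\}$ is a stable ideal. If $S$ is a domain, an $a$--stable semivaluation with zero kernel extends to a valuation of the fraction field with $A\leq a$. We put
$$\tilde\eta(x)=\lim_{m\to\infty}\eta(x^m)/m=\sup_m\eta(x^m)/m.$$

The next lemma adds stability to the argument of \cite[Theorem 1.2.1]{Ber}.

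\begin{lemma}\label{zorn}
If $\eta$ is $a$--stable and $\tilde\eta(g)<\infty$, then there is an $a$--stable semivaluation $\zeta\geq\eta$ with $\zeta(g)=\tilde\eta(g)$.
\end{lemma}

\begin{proof}
Taking the limit along powers of $p$, we see that $\tilde\eta$ is an order function. It is \emph{radical}, meaning that $\tilde\eta(x^m)=m\tilde\eta(x)$ for $m\geq1$. To see that it is $a$--stable, let $y=\phi(x)$, where we may assume $\tilde\eta(y)<\infty$. Iterating the identity $x^iy^j=\phi(x^{pi+1}y^{p(j-1)})$ gives
$$y^2=\phi^e(x^iy^{2q-pi}),\qquad i=(q-1)/(p-1).$$
Thus $q\,\eta(y^2)\geq\eta(x^i)+\eta(y^{2q-pi})-(q-1)a$. Dividing by $q$ and passing to the limit,
$$2\tilde\eta(y)\geq\frac{\tilde\eta(x)}{p-1}+\Big(2-\frac p{p-1}\Big)\tilde\eta(y)-a,$$
which is the required inequality.

If $\zeta$ is radical and $a$--stable, and $\zeta(h)<\infty$, define the increasing limit
$$\zeta_h(x)=\lim_{m\to\infty}\big(\zeta(xh^m)-m\zeta(h)\big).$$
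This is a radical order function with $\zeta_h\geq\zeta$ and $\zeta_h(hx)=\zeta(h)+\zeta_h(x)$. It is $a$--stable because $\phi(xh^{pm})=h^m\phi(x)$.

Consider the radical $a$--stable order functions $\zeta\geq\eta$ that satisfy $\zeta(gx)=\tilde\eta(g)+\zeta(x)$ for all $x$. This set contains $(\tilde\eta)_g$. It is closed under suprema of chains and under $\zeta\mapsto\zeta_h$. A maximal element satisfies $\zeta=\zeta_h$ whenever $\zeta(h)<\infty$, so it is a semivaluation.
\end{proof}

\begin{definition}
A \emph{filtered subring} of a Cartier field $(K,L,\phi)$ of dimension $d$ is a subring $V=\bigcup_{m\geq0}V_m$ with fraction field $K$, where the $V_m$ are increasing finite dimensional $L$--subspaces such that $1\in V_0$, $V_iV_j\subseteq V_{i+j}$, and
$$\phi(V_m)\subseteq V_{m/p+N}$$
for some integer $N\geq1$. Here real indices are rounded down. We say that $V$ is \emph{$N$--bounded} if moreover $V_1$ contains a transcendence basis of $K/L$ and $\dim_LV_m\leq N(m+1)^d$ for all $m$.
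\end{definition}

Note that $\phi^e(V_m)\subseteq V_{m/q+2N}$. In the bounded case we also have $\dim_LV_m\geq m^d/d!$.

\begin{lemma}\label{descent}
Let $V$ be a filtered subring and $y_1,\dots,y_d\in V_D$ a transcendence basis. Put $N_1=dD+2N+1$.
\begin{enumerate}
\item[(a)] The space $V_{N_1}$ spans $K$ over $L(y)$.
\item[(b)] Some nonzero $c\in V$ lies in every nonzero stable ideal of $V$. We call $c$ a \emph{test element}.
\item[(c)] If $A(v)<\infty$, there is $C$ such that $v\leq Cm$ on $V_m\setminus\{0\}$ for all $m\geq1$. If $v$ vanishes on $V_{N_1}\setminus\{0\}$, one can take $C=p\max\{A(v),0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a basis $(u_i)$ of $K/L(y)$ in some $V_{m_0}$. Let $0\neq h\in V_m$ and $q\geq m+m_0$. The elements $hu_i\ell y^\alpha$, with $\ell\in L$ and $0\leq\alpha_j<q$, span $K$ over $L(y)^q$. Therefore the elements $\phi^e(hu_i\ell y^\alpha)$ span $K$ over $L(y)$. They lie in $V_{N_1}$, which proves (a).

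They also lie in any stable ideal containing $h$. So each nonzero stable ideal meets $V_{N_1}$ in a nonzero subspace. These ideals are closed under finite intersections, so such a subspace of least dimension is contained in all the others. This proves (b).

For (c), take $q\leq p(m+m_0)$ and apply (\ref{iterate}) to some $hu_i\ell y^\alpha$ not killed by $\phi^e$. We get
$$v(h)\leq(q-1)A(v)+q\max v(V_{N_1}\setminus\{0\})-v(u_iy^\alpha).$$
The maximum is finite because $v$ is trivial on $L$. This gives the first assertion. For the second, apply the inequality to high powers of $h$.
\end{proof}

\begin{lemma}\label{relation}
Let $V$ be $N$--bounded, $y_1,\dots,y_d\in V_D$ a transcendence basis, and $H=d!\,N(D+2)^d$. For $m\geq1$, each $x\in V_m$ is a root of a nonzero polynomial of degree at most $H$, whose coefficients lie in $L[y]$ and have degree at most $Hm$.
\end{lemma}

\begin{proof}
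There are at least $(H+1)(Hm)^d/d!$ expressions $x^iy^\alpha$ with $0\leq i\leq H$ and $|\alpha|\leq Hm$. They lie in $V_{(D+1)Hm}$, which has smaller dimension.
\end{proof}

Let $w$ be an Abhyankar valuation, and let $\bar V_m$ be the span of the initial forms of the elements of $V_m$. Then $\dim_L\bar V_m=\dim_LV_m$, and $\bar V=\bigcup\bar V_m$ is a filtered subring of $K_w$, with the same $N$. The \emph{complexity} of $w$ is the least $m\geq1$ such that $\bar V_m$ contains a transcendence basis of $K_w/L$. If it is at most $D$, then $w$ extends a Gauss valuation of $L(y)$ for some transcendence basis $y_1,\dots,y_d\in V_D$.

From now on, a \emph{uniform} constant is one that depends only on $p$, $\trdeg(K/k)$ and the parameters named.

\begin{lemma}\label{move}
Given $N$ and $D$, there is a uniform $\epsilon>0$ with the following property. Let $V$ be $N$--bounded, $m\geq1$ and $g\in V_m$. If an Abhyankar valuation $w$ of complexity at most $D$ satisfies $A(w)\leq\epsilon$ and $w(g)\leq-m/2$, then some Abhyankar valuation $w'$ satisfies $A(w')\leq0$ and $w'(g)<0$.
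\end{lemma}

\begin{proof}
Choose $y_1,\dots,y_d\in V_D$ such that $w$ extends the Gauss valuation $\gamma_u$ with weights $u\in\RR^d$. Let $w'$ be an extension to $K$ of any $\gamma_{u'}$. For $0\neq x\in V_j$ with $j\geq1$, two terms of the relation in Lemma \ref{relation} have equal value. So $w'(x)=\ell(u')$ for some $\ell$ in the finite set $\Lambda_j$ of linear forms
$$\langle\alpha-\beta,\,\cdot\,\rangle/i,\qquad|\alpha|,|\beta|\leq Hj,\quad1\leq i\leq H.$$
These forms have norm at most $2Hj$.

Apply Lemma \ref{descent}(a) in $K_{w'}$. It shows that $K_{w'}$ is spanned over its $p$--th powers by the initial forms of elements of $V_{D'}$, where $D'=N_1+pdD$. One of these is not killed by $\phi_{w'}$. Hence
\begin{equation}\label{attained}
(p-1)A(w')=w'(x)-p\,w'(\phi(x))\quad\text{for some $x$ with }x,\phi(x)\in V_{D'+N}.
\end{equation}
In particular, $A(w')=\ell(u')$ for some $\ell$ in a uniform finite set $\Lambda$ of linear forms.

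We claim that for every $u'$ one can choose $w'$ so that
\begin{equation}\label{lip}
|w'(x)-w(x)|\leq2Hj\,|u'-u|\qquad(j\geq1,\ 0\neq x\in V_j).
\end{equation}
Since $\gamma_{u'}$ has finitely many extensions, it is enough to treat finitely many pairs $(x,j)$. Let $K'$ be a normal closure of $K/L(y)$ and put $u(s)=u+s(u'-u)$. The pairs formed by $s\in[0,1]$ and an extension of $\gamma_{u(s)}$ to $K'$ make up a compact space for pointwise convergence, because each nonzero element of $K'$ has bounded values on them. So there is a largest $s_0$ for which some extension $w_0$ of $\gamma_{u(s_0)}$ satisfies our finitely many inequalities, with $u(s_0)$ in place of $u'$.

Suppose that $s_0<1$. By compactness, a net of extensions $w_s$ of $\gamma_{u(s)}$, with $s>s_0$ tending to $s_0$, converges to an extension of $\gamma_{u(s_0)}$. The automorphisms of $K'/L(y)$ permute these extensions transitively, so we may take the limit to be $w_0$. As $\Lambda_j$ is finite, far enough in the net we have $w_s(x)=\ell(u(s))$ and $w_0(x)=\ell(u(s_0))$ with the same $\ell\in\Lambda_j$. This contradicts the choice of $s_0$ and proves the claim.

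By (\ref{attained}) and (\ref{lip}), we have $A(w')\leq\epsilon+C|u'-u|$ with $C$ uniform. Enlarge $C$ so that it bounds the norms of the forms in $\Lambda$, and so that the distance from any point $u$ to the common kernel of a subset $\Lambda'\subseteq\Lambda$ is at most $C\max_{\ell\in\Lambda'}|\ell(u)|$. Put $\rho=2+2C^2$. For some $\delta=\rho^i\epsilon$ with $0\leq i\leq|\Lambda|$, no $|\ell(u)|$ with $\ell\in\Lambda$ lies in $(\delta,\rho\delta]$. Let $u'$ be the nearest point to $u$ in the common kernel of those $\ell$ with $|\ell(u)|\leq\delta$. Then $|u'-u|\leq C\delta$, and each $\ell\in\Lambda$ satisfies either $\ell(u')=0$ or $|\ell(u')|>(2+C^2)\delta$. Since $A(w')\leq(1+C^2)\delta$, we conclude that $A(w')\leq0$. Finally,
$$w'(g)\leq-m/2+2HmC\rho^{|\Lambda|}\epsilon,$$
and this is negative if $\epsilon$ is small enough.
\end{proof}

\section{Cylinder valuations and monomial valuations}
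We first single out the valuations whose complexity will be bounded.

\begin{definition}
Let $V$ be $N$--bounded and $w$ an Abhyankar valuation. Let $B_w$ be the ring of all $x\in\bar V$ such that $\xi(x)\geq0$ for every Abhyankar valuation $\xi$ of $K_w$ that is trivial on $L(\bar V_1)$ and has $A(\xi)\leq0$. We call $w$ \emph{extremal} if it does not vanish identically on $V_1\setminus\{0\}$ and $\trdeg(B_w/L)=d$.
\end{definition}

\begin{lemma}\label{criterion}
Let $w$ be an Abhyankar valuation that does not vanish identically on a finite set $\cF\subset V_1\setminus\{0\}$. Let $R\subseteq V$ be an $L$--subalgebra of transcendence degree $d$, and let $0\neq h\in V$. Suppose that for each nonzero $x\in R$ and all large $j$, the valuation $w$ minimizes $v(h^jx)$ among the valuations $v$ with $v=w$ on $\cF$ and $A(v)\leq A(w)$. Then $w$ is extremal.
\end{lemma}

\begin{proof}
Let $\xi$ be as in the definition of $B_w$. For small $s$, the valuation $w_s$ of Lemma \ref{perturb} is one of the competitors $v$. Hence $\bar h^j\bar x\in B_w$ for all large $j$. So the fraction field of $B_w$ contains $\gr_wR$. This ring has transcendence degree $d$, since $w$ is Abhyankar on the fraction field of $R$.
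\end{proof}

We prove a finiteness statement, a boundedness statement and a gap statement together.

\begin{theorem}\label{main}
The following hold for Cartier fields of any dimension $d$.
\begin{enumerate}
\item[$(F_d)$] For every finite $\cF\subset K^\times$, there is a finite union $\Sigma$ of cones of charts for $\cF$ with the following property. If $A(v)<\infty$ and $g\in L[\cF]$, then some $v'\in\Sigma$ satisfies $v'=v$ on $\cF$, $v'(g)\leq v(g)$ and $A(v')\leq A(v)$.
\item[$(B_d)$] Given $N$, there is a uniform bound for the complexity of the extremal valuations of $N$--bounded subrings.
\item[$(G_d)$] Given $N$, there is a uniform $\epsilon>0$ with the following property. Let $V$ be $N$--bounded, $m\geq1$ and $g\in V_m$. If a valuation $v$ satisfies $A(v)\leq\epsilon$ and $v(g)\leq-m/2$, then some Abhyankar valuation $v'$ satisfies $A(v')\leq0$ and $v'(g)<0$.
\end{enumerate}
\end{theorem}

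For $d=0$ the only valuation is the trivial one, and the statements are clear. The inductive step consists of Lemmas \ref{GtoB}, \ref{BtoF} and \ref{FtoG}. We shall use two facts on polyhedra. A concave piecewise linear function, bounded below on a nonempty polyhedron that contains no line, attains its minimum at a vertex. A linear image of a polyhedron is closed.

\begin{lemma}\label{GtoB}
If $(G_j)$ holds for all $j<d$, then $(B_d)$ holds.
\end{lemma}

\begin{proof}
Let $w$ be extremal. Let $M_i$ be the least $m\geq1$ with $\trdeg(L(\bar V_m)/L)\geq i$, and put $M=M_d$. An initial form of nonzero degree is transcendental, so $M_1=1$. We show by descending induction on $r\geq1$ that $M\leq C_rM_r$ with $C_r$ uniform. Assume this for $r+1$. We may suppose that $M':=M_{r+1}-1\geq M_r$. Then $M\leq2C_{r+1}M'$, and the field $L'=L(\bar V_{M'})$ has transcendence degree $r$ over $L$.

\emph{Step 1. The spaces $W_m=L'\bar V_{mM}$ form an $N'$--bounded subring of $(K_w,L',\phi_w)$, with $N'$ uniform.}
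The space $W_1$ contains a transcendence basis. With $n=\trdeg(K/k)$ we have $[L':L'^p]\leq p^n$, so $L'$ is generated over $LL'^p$ by at most $n$ elements of $\bar V_{M'}$. Thus $L'\subseteq L'^p\bar V_{npM}$, and $\phi_w(W_m)\subseteq W_{m/p+n+N+1}$.

For the growth condition we use an argument in the style of Freiman's lemma on sumsets. Give $\QQ$--independent real weights to $r$ algebraically independent elements of $\bar V_{M'}$, and extend the Gauss valuation to a valuation $\nu$ of $L'$. The finite set $\Gamma=\nu(\bar V_{M'}\setminus\{0\})$ affinely spans a $\QQ$--vector space of dimension $r$. Choose $s_0,\dots,s_r\in\bar V_{M'}$ whose values span a simplex of maximal volume. In the affine coordinates given by this simplex, $\Gamma\subseteq[-1,1]^r$. Therefore the spaces $s^{3\alpha}\bar V_{M'}$, for $\alpha\in\ZZ_{\geq0}^{r+1}$ with $|\alpha|=m$, have disjoint sets of values. Their sum is direct, so
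$$\dim_L(L'\cap\bar V_{(3m+1)M})\geq\frac{(m+1)^rM'^d}{r!\,d!}.$$
Multiplying this space by an $L'$--basis of $W_m$ chosen in $\bar V_{mM}$, we obtain
$$\dim_{L'}W_m\cdot\frac{(m+1)^rM'^d}{r!\,d!}\leq\dim_L\bar V_{(4m+1)M}\leq N\big(4(m+1)M\big)^d.$$
Hence $\dim_{L'}W_m\leq N'(m+1)^{d-r}$ for a uniform $N'$.

\emph{Step 2. A valuation with small $A$.}
Choose algebraically independent $y_1,\dots,y_r\in\bar V_{M_r}$, and put $L_1=L(y)$ and $U_m=L_1\bar V_m$. The field $L_1$ is spanned over $LL_1^p$ by the $y^\alpha$ with all $\alpha_i<p$. So
$$\phi_w(U_m)\subseteq U_{m/p+\beta},\qquad\beta=rM_r+N.$$
Thus $U=\bigcup U_m$ is a filtered subring of $(K_w,L_1,\phi_w)$. For nonzero $x\in U$ let $\deg x$ be the least $m\geq0$ with $x\in U_m$. The order function $\eta=-\deg$ is $2\beta$--stable.

Let $c$ be a test element of $U$. Clearing denominators, we take $c\in\bar V$. Since $c$ is algebraic over $B_w$, the ideal $c\bar V$ contains a nonzero $g\in B_w$. After multiplying by an element of $B_w$, we may assume that $g$ is transcendental over $L_1$. Some Abhyankar valuation of $K_w/L_1$ is then positive on $g$, and Lemma \ref{descent}(c) shows that $\mu=-\tilde\eta(g)$ is positive.

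Lemma \ref{zorn} gives a $2\beta$--stable semivaluation $\zeta\geq\eta$ with $\zeta(g)=-\mu$. Its kernel does not contain $c$, so it is zero. Hence $\zeta$ is a valuation of $K_w$ with $A(\zeta)\leq2\beta$. It is nonnegative on $L_1$, so it is trivial on $L_1$ and on the algebraic extension $L'$.

For large $j$, the integer $m=\lceil\deg(g^j)/M\rceil$ satisfies $1\leq m\leq2j\mu/M$. So $\xi=\zeta/M$ satisfies
$$g^j\in W_m,\qquad\xi(g^j)\leq-m/2,\qquad A(\xi)\leq2\beta/M.$$
Let $\epsilon$ be given by $(G_{d-r})$ for $N'$. If $2\beta/M\leq\epsilon$, we get an Abhyankar valuation $\xi'$, trivial on $L'\supseteq L(\bar V_1)$, with $A(\xi')\leq0$ and $\xi'(g)<0$. This contradicts $g\in B_w$. Therefore $M<2(r+N)M_r/\epsilon$.
\end{proof}

\begin{lemma}\label{cover}
Fix an $N$--bounded subring $V$, a finite set $\cF\subset K^\times$ and $D\geq1$. There are finitely many charts for $\cF$ such that each Abhyankar valuation of complexity at most $D$ is nonnegative on one of them.
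\end{lemma}

\begin{proof}
Otherwise there is an ultrafilter on the set of these valuations such that, for each chart $B$, almost no $w$ is nonnegative on $B$. The valuations $w$ define a Krull valuation $\nu$ of the ultrapower $K^\#$, trivial on $L^\#$. As charts are finitely generated, $\nu$ is nonnegative on none of them. By Lemma \ref{chart}, it suffices to show that $\nu|_K$ is Abhyankar.

Each $w$ is a Gauss valuation in some $d$ elements of $V_D$. These define $y_1,\dots,y_d\in L^\#V_D$, which are algebraically independent over $L^\#$, and $\nu$ is a Gauss valuation on $L^\#(y)$. Choose $L_1\subseteq L^\#$, finitely generated over $L$, with $y_i\in L_1V_D$. The field $L_1K$ is finite over $L_1(y)$. So $\nu$ is Abhyankar on $L_1K$, hence also on $K$.
\end{proof}

\begin{lemma}\label{BtoF}
If $(B_d)$ and $(F_{d-1})$ hold, then $(F_d)$ holds.
\end{lemma}

\begin{proof}
\emph{Step 1. Reductions.}
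We may enlarge $\cF$. So assume that it contains $1$, is closed under inversion, and generates $K$ over $L$. The ring $R=L[\cF]$ is finite over $R^p$. After adding to $\cF$ a suitable element of $R$ and its inverse, we therefore have $1\in\phi(R)\subseteq R$. Let $V_m$ be the $L$--span of the products of $m$ elements of $\cF$. Extracting $p$--th powers from such products, we see that $V=R$ is $N$--bounded for some $N$. Let $D$ be given by $(B_d)$, and let $\Sigma$ be the union of the cones of the charts in Lemma \ref{cover}.

Let $v_0$ be a valuation with $A(v_0)<\infty$. If it vanishes on $\cF$, then $v_0\geq0$ on $R$, and $A(v_0)\geq0$ because $1\in\phi(R)$. In this case we take $v'$ trivial. Otherwise we rescale so that $v_0(t)=1$ for some $t\in\cF$. Choose rational numbers $\tau_f\leq v_0(f)$ for $f\in\cF$, with $\tau_1=0$. Put
$$F=L(t),\qquad\cR=\bigoplus_{m\geq0}\cR_m=\bigoplus_{m\geq0}FV_mT^m\subset K[T],\qquad\kappa=2N+2.$$
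Since $\phi(FV_m)\subseteq FV_{m/p+N+1}$, we obtain a $p^{-1}$--linear map of $\cR$ by setting
\begin{equation}\label{Phi}
\Phi(gT^m)=\phi(g)T^{(m+(p-1)\kappa)/p}
\end{equation}
when the exponent is an integer, and $\Phi(gT^m)=0$ otherwise.

For $a\in\RR$, let $P(a)$ be the set of pairs $\pi=(v,\lambda)$, with $v$ a valuation and $\lambda\in\RR$, such that
$$v(t)=1,\qquad v(f)+\lambda\geq\tau_f\quad(f\in\cF),\qquad A(v)-\kappa\lambda\leq a.$$
In particular $\lambda\geq0$. The set $P(a)$ contains $(v_0,\lambda)$ for large $\lambda$. Let $P_\Sigma(a)$ be the subset where $v\in\Sigma$. It is a finite union of polyhedra containing no line.

We view $\pi$ as the $a$--stable valuation $\pi(\sum g_mT^m)=\min_m(v(g_m)+m\lambda)$ of $\cR$. The elements $fT$ generate $\cR$ over $F$, so
$$\chi_a=\inf_{\pi\in P(a)}\pi$$
is finite on nonzero elements. It is an $a$--stable order function. Call $a$ \emph{good} if $\chi_a$ is the minimum of finitely many $(w_i,\lambda_i)\in P(a)$ with $w_i$ Abhyankar. We will show that every $a$ is good.

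\emph{Step 2. A number $a$ is good if and only if $\chi_a$ is the infimum over $P_\Sigma(a)$.}
If the latter holds, then $\chi_a$ is the minimum over the vertices, so $a$ is good. Conversely, write $\chi_a=\min_i\pi_i$ with $\pi_i=(w_i,\lambda_i)$, using as few Abhyankar points as possible. For each $i$ there is a homogeneous $h_i\neq0$ with $\pi_i(h_i)<\pi_{i'}(h_i)$ for all $i'\neq i$. Clearing denominators, we take its coefficient in $R$. For homogeneous $x\neq0$ and large $j$,
\begin{equation}\label{peak}
\chi_a(h_i^jx)=\pi_i(h_i^jx)<\pi_{i'}(h_i^jx)\qquad(i'\neq i).
\end{equation}
Comparing $\pi_i$ with the pairs $(v,\lambda_i)$, we see from Lemma \ref{criterion} that $w_i$ is extremal. So it is nonnegative on one of our charts. By (\ref{retract}), we may replace it by its retraction.

\emph{Step 3. Large numbers are good, and so are decreasing limits of good numbers.}
Choose $b>0$ with all $b\tau_f\in\ZZ$. For $f\in\cF$, let $B_f$ be the integral closure in $K$ of the $L[t]_{(t)}$--algebra generated by the elements $(f'/f)^bt^{b(\tau_f-\tau_{f'})}$, for $f'\in\cF$. For $v$ with $v(t)=1$, put $\lambda(v)=\max_f(\tau_f-v(f))$. Then $v\geq0$ on $B_f$ exactly when $f$ attains this maximum. Let the $w_i$ be the valuations of the minimal primes of $t$ in the rings $B_f$, normalized by $w_i(t)=1$. They are Abhyankar and finite in number.

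Given $0\neq g\in FV_m$, let $c=\min_i(w_i(g)+m\lambda(w_i))\in\QQ$. For sufficiently divisible $j$, the function $(g/f^m)^jt^{j(m\tau_f-c)}$ lies in $B_f[1/t]$ and has no pole along $t=0$. So it lies in the normal ring $B_f$. It follows that $v(g)+m\lambda(v)\geq c$ for every $v$ with $v(t)=1$. Hence each $a\geq\max_iA(w_i)$ is good.

Now let good numbers $a$ decrease to $a_0$, and fix a homogeneous $x\neq0$. Consider the set of all $a$ for which some $\pi\in P_\Sigma(a)$ has $\pi(x)\leq\chi_{a_0}(x)$. It contains our good numbers by Step 2. It is closed, being a finite union of linear images of polyhedra. So it contains $a_0$, and $a_0$ is good by Step 2.

It remains to show that if $a_0$ is good, then so is $a_0-\delta$ for all small $\delta>0$. This takes Steps 4--6.

\emph{Step 4. A candidate for $\chi_{a_0-\delta}$.}
Write $\chi^0=\chi_{a_0}=\min_i\pi_i$ with a minimal family, as in Step 2. Put $K_i=K_{w_i}$ and $\bar F=L(\bar t)$. Call $i$ \emph{active} if $A(w_i)-\kappa\lambda_i=a_0$. For such $i$, let $Q_i$ be the set of pairs $(\xi,\mu)$, with $\xi$ a valuation of $K_i/\bar F$ and $\mu\in\RR$, such that
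$$A(\xi)-\kappa\mu\leq-1,\qquad\xi(\bar f)+\mu\geq0\ \text{ whenever }w_i(f)+\lambda_i=\tau_f.$$
If $\xi$ is Abhyankar, Lemma \ref{perturb}(b) gives points
\begin{equation}\label{ray}
((w_i)_s,\lambda_i+s\mu)\in P(a_0-s)\subseteq P(a_0)
\end{equation}
for small $s>0$. So for every nonzero $x=gT^m\in\cR$ with $\pi_i(x)=\chi^0(x)$, the function $\xi(\bar g)+m\mu$ is nonnegative on the Abhyankar points of $Q_i$.

By Lemma \ref{perturb}(a), all these $\bar g$ lie in one finitely generated $\bar F$--algebra. Apply $(F_{d-1})$ to $(K_i,\bar F,\phi_{w_i})$, with a finite set containing generators of this algebra and the $\bar f$. The resulting cones cut out in $Q_i$ finitely many polyhedra containing no line. Let $Q_i^0$ be the set of their vertices. Then, for each $x$ as above and each point of $Q_i$, there is a point of $Q_i^0$ at which $\xi(\bar g)+m\mu$ is no larger.

For small $\delta>0$, the following finitely many points lie in $P(a_0-\delta)$:
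\begin{itemize}
\item the points (\ref{ray}) with $s=\delta$, for $i$ active and $(\xi,\mu)\in Q_i^0$;
\item the points $\pi_i$, for $i$ not active;
\item the points $(w_i,\lambda_i+1)$, for all $i$.
\end{itemize}
Let $\chi'$ be their minimum and put $\chi=\chi_{a_0-\delta}$. Then
\begin{equation}\label{sandwich}
\chi^0\leq\chi\leq\chi'\leq\chi^0+m\quad\text{on }\cR_m.
\end{equation}
We must prove that $\chi=\chi'$.

\emph{Step 5. Comparison on the graded ring.}
By (\ref{sandwich}), the three norms give the same completion of $\cR_m$. It is a vector space over $L(\!(t)\!)$ of dimension $O(m^{d-1})$. Two norms on a finite dimensional space over a complete discretely valued field have a common orthogonal basis. The sum of their differences on that basis is the difference of the induced norms on the determinant; see \cite[\S\S1--2]{BE}. By density, we can choose such bases in $\cR_m$. For two of our norms $\alpha\leq\beta$, let $\vol_m(\alpha,\beta)$ be the sum of $\beta-\alpha$ over such bases in degrees $0,\dots,m$. Thus
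\begin{equation}\label{additive}
\vol_m(\chi^0,\chi)+\vol_m(\chi,\chi')=\vol_m(\chi^0,\chi')=O(m^{d+1}).
\end{equation}

Let $S=\bar F\otimes_{L[\bar t^{\pm1}]}\gr_{\chi^0}\cR$, graded by the degree in $T$, and let $[x]\in S$ be the initial form of a homogeneous $x\in\cR$. There is an embedding $S\subseteq\prod_iK_i[T]$. The $i$--th component of $[gT^m]$ is $\bar gT^m$ if $\pi_i(gT^m)=\chi^0(gT^m)$, and is zero otherwise. Let $S_i$ be the image of $S$ in the $i$--th factor, and let $J_i\subseteq S$ be the ideal of elements whose other components vanish. By (\ref{peak}), $J_i\neq0$ and $S_i$ has fraction field $K_i(T)$.

Since $\chi^0$ is $a_0$--stable, $\Phi$ induces a $p^{-1}$--linear map $\bar\Phi$ of $S$. On an active factor it is given by (\ref{Phi}) with $\phi_{w_i}$ in place of $\phi$. On the other factors it is zero. For active $i$, the ring $S_i$ is therefore a filtered subring of $(K_i(T),\bar F,\bar\Phi)$. Choose a test element $c_i$ of $S_i$. It lies in each of the nonzero stable ideals $\bar\Phi^e(J_i)\subseteq J_i$. For the other indices choose any nonzero $c_i\in J_i$. Then $c=\sum_ic_i^2$ is a nonzerodivisor of $S$.

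Define $\eta$ on $S$ by letting $\{\eta\geq s\}$ be the $\bar F$--span of the $[x]$ with $\chi(x)\geq\chi^0(x)+s$. Define $\eta'$ in the same way from $\chi'$. The initial forms of common orthogonal bases for $\chi^0$ and $\chi$ give an $\bar F$--basis of $S$, and $\{\eta\geq s\}$ is spanned by those with $\chi-\chi^0\geq s$. So $\eta$ is a nonnegative order function, finite on $S\setminus\{0\}$, and
\begin{equation}\label{integral}
\vol_m(\chi^0,\chi)=\int_0^\infty\dim_{\bar F}\{y\in S_{\leq m}\mid\eta(y)\geq s\}\,ds.
\end{equation}
The same holds for $\chi'$ and $\eta'$. If $\chi(x)\geq\chi^0(x)+s$ and $\bar\Phi[x]\neq0$, then $p\chi^0(\Phi x)=\chi^0(x)-(p-1)a_0$. Stability of $\chi$ then gives
$$p\big(\chi(\Phi x)-\chi^0(\Phi x)\big)\geq s+(p-1)\delta.$$
As $\bar F$ is spanned over $\bar F^p$ by initial forms of elements of $F$, it follows that $\eta$ is $(-\delta)$--stable.

We claim that
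\begin{equation}\label{compare}
\eta(cy)\geq\eta'(y)\qquad(y\in S).
\end{equation}
It is enough to show that $\eta(c_i^2[x])\geq\chi'(x)-\chi^0(x)$ for each $i$ and each nonzero $x=gT^m$. We may assume that $\pi_i(x)=\chi^0(x)$, since otherwise $c_i[x]=0$. If $i$ is not active, then $\chi'(x)=\chi^0(x)$ and we are done.

Let $i$ be active and put $y=c_i[x]$. Writing $c_i=\bar\Phi^e(b_e)$, we have $c_iy=\bar\Phi^e(b_ey^q)$, so $q\,\eta(c_iy)\geq\eta(y^q)$. Hence $\tilde\eta(y)\leq\eta(c_iy)<\infty$. Lemma \ref{zorn} gives a $(-\delta)$--stable semivaluation $\zeta\geq\eta\geq0$ with $\zeta(y)=\tilde\eta(y)$. Since $\zeta(c_i)$ is finite, $\zeta$ factors through $S_i$. Its kernel there is zero, because $c_i$ is a test element. Thus $\zeta$ is a valuation of $K_i(T)$, trivial on $\bar F$.

Put $\xi=\delta^{-1}\zeta|_{K_i}$ and $\mu=\delta^{-1}\zeta(T)$. Stability on $K_iT^\kappa$ says that $A(\xi)-\kappa\mu\leq-1$. If $w_i(f)+\lambda_i=\tau_f$, then $\pi_i(fT)=\chi^0(fT)$, so $\bar fT\in S_i$ and $\xi(\bar f)+\mu\geq0$. Therefore $(\xi,\mu)\in Q_i$. For a suitable $(\xi^0,\mu^0)\in Q_i^0$ we obtain
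$$\eta(c_i^2[x])\geq\zeta(y)\geq\delta(\xi(\bar g)+m\mu)\geq\delta(\xi^0(\bar g)+m\mu^0)\geq\chi'(x)-\chi^0(x).$$
The last inequality is Lemma \ref{perturb}(b). It applies to $g\in FR$ because $w_i$ and $(w_i)_\delta$ agree on $F$, and $\xi^0$ is trivial on $\bar F$. This proves (\ref{compare}).

Let $c\in S_{\leq m_1}$. Multiplication by $c$ is injective, so (\ref{additive}), (\ref{integral}) and (\ref{compare}) give
\begin{equation}\label{increment}
\vol_{m+m_1}(\chi^0,\chi)\geq\vol_m(\chi^0,\chi)+\vol_m(\chi,\chi').
\end{equation}

\emph{Step 6. The equality $\chi=\chi'$.}
Suppose that it fails. Then there are $x\in\cR_{m_0}$ and $\pi=(v,\lambda)\in P(a_0-\delta)$ with $\gamma=\chi'(x)-\pi(x)>0$. By Lemma \ref{descent}(c), $|v|\leq Cj$ on $V_j\setminus\{0\}$ for some $C$. On the other hand, $\dim_LV_j\geq j^d/d!$. So for some $\epsilon>0$ and every $j\geq1$, we can find at least $\epsilon j^{d-1}$ elements $g_\alpha\in V_j$ with $L$--independent initial forms for $v$, and with values in one half-open interval of length one. These elements are orthogonal for $v$ over $F$.

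Fix a large integer $b$, and consider the elements $x^{bj}g_\alpha T^i$ with $j\leq i<2j$. There are at least $\epsilon j^d$ of them, and they are orthogonal for $\pi$. On each of them $\chi'-\pi\geq bj\gamma-C'j\geq j$, where $C'$ is independent of $b$ and $j$. Hence
$$\chi'\geq\pi+j\geq\chi+j$$
on their span. Since $\chi\leq\pi$, they stay independent in the completion.

Let $m\geq(bm_0+2)j$. In common orthogonal bases for $\chi$ and $\chi'$ in degrees at most $m$, at least $\epsilon j^d$ vectors must satisfy $\chi'-\chi\geq j$. Otherwise the span of the remaining vectors would meet our subspace nontrivially. It follows that $\vol_m(\chi,\chi')\geq\epsilon'm^{d+1}$ for some $\epsilon'>0$ and all large $m$. Summing (\ref{increment}) now contradicts the bound in (\ref{additive}).

\emph{Step 7. Conclusion.}
By Steps 3--6, every real number is good. Take $a=A(v_0)$, so that $(v_0,0)\in P(a)$, and let $0\neq g\in R$. For each large $m$, some vertex $(v',\lambda')$ of $P_\Sigma(a)$ satisfies $v'(g)+m\lambda'\leq v_0(g)$. There are finitely many vertices, so one of them does so with $\lambda'=0$. Thus
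$$v'\in\Sigma,\qquad v'(f)\geq\tau_f\quad(f\in\cF),\qquad v'(g)\leq v_0(g),\qquad A(v')\leq A(v_0).$$
The set $\Sigma$ does not depend on the $\tau_f$, and the set of tuples $(\tau_f)$ for which such a $v'$ exists is closed. So we may take $\tau_f=v_0(f)$. As $\cF$ is closed under inversion, we then have $v'=v_0$ on $\cF$.
\end{proof}

\begin{lemma}\label{FtoG}
If $(B_d)$ and $(F_d)$ hold, then $(G_d)$ holds.
\end{lemma}

\begin{proof}
Let $v$ and $g$ be as in $(G_d)$, and suppose that every Abhyankar valuation with $A\leq0$ is nonnegative on $g$. We derive a contradiction when $\epsilon$ is below a uniform bound. Choose a transcendence basis $y_1,\dots,y_d\in V_1$, and take $N_1$ and $H$ from Lemmas \ref{descent} and \ref{relation} with $D=1$.

Suppose that $v$ vanishes on $V_{N_1}\setminus\{0\}$. Then $v\geq0$ on $L[y]$, so the leading coefficient of the relation for $g$ in Lemma \ref{relation} has value at least $-v(g)\geq m/2$. By Lemma \ref{descent}(c), its value is at most $p\epsilon Hm$. This is impossible for $\epsilon<1/(2pH)$. So there is a nonzero $t\in V_{N_1}$ with $v(t)\neq0$.

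Let $P$ be the set of valuations with $A\leq\epsilon$ that agree with $v$ on $t,y_1,\dots,y_d$. Apply $(F_d)$ to $\{t,y_1,\dots,y_d,g\}$. For each resulting cone $\sigma$, the recession cone of a nonempty $P\cap\sigma$ consists of Abhyankar valuations with $A\leq0$. By our assumption, the value of $g$ is therefore bounded below on $P\cap\sigma$. So is the value of each element of $R=L[y,g]$.

On $R$, the infimum over $P$ is thus a minimum of finitely many Abhyankar valuations $w_i\in P$. Take a minimal such family, and a member $w$ with $w(g)\leq v(g)$. There is a nonzero $h\in R$ on which $w$ is strictly smaller than the other members. Lemma \ref{criterion} shows that $w$ is extremal for the filtration $(V_{jN_1})_{j\geq0}$, which is $N'$--bounded for a uniform $N'$. By $(B_d)$, the complexity of $w$ is uniformly bounded. Lemma \ref{move} now gives the contradiction.
\end{proof}

Theorem \ref{main} is proved, and we turn to the statements in the introduction.

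\begin{proof}[Proof of Theorem \ref{thmA}]
Using a finite open cover, we may assume that $X=\Spec R$, that $K_X$ is the divisor of a form $\omega$, and that $j(K_X+\Delta)$ is the divisor of a function $h$, for some $j>0$. Take $L=k$ and $\phi$ as in Remark \ref{usual}. Then $a(v)=A(v)-v(h)/j$ for all rational multiples $v$ of divisorial valuations. Let $\cF$ consist of $h$, nonzero generators of $R$, nonzero generators of the ideals of the $Y_i$, and the ratios of the latter. Apply $(F_d)$ with $d=\dim X$.

In the cone of each chart, the valuations nonnegative on $R$ form a face. Inverting the $z_i$ that have weight zero on this face, we get a smooth variety mapping birationally to $X$. Since $\cF$ contains the ratios, the ideal of each $Y_i$ is generated there by one monomial. So the rational points of the face form an adapted cone. Let $\Sigma$ be the union of these cones.

Given $\nu$, the conditions $v=\nu$ on $\cF$ and $A(v)\leq A(\nu)$ define a polyhedron in each face. The linear forms involved are fixed and rational, and the constants are integers. So the vertices have weights in $\frac1b\ZZ$, with $b$ independent of $\nu$. They satisfy $v(Y_i)=\nu(Y_i)$ and $a(v)\leq a(\nu)$.

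Choose $h_0\in R$ that does not vanish on $c_X(\nu)$, but vanishes on every center of a vertex that does not contain $c_X(\nu)$. Let $0\neq g\in R$. By $(F_d)$ and concavity, for each $m$ some vertex $v$ satisfies $v(gh_0^m)\leq\nu(g)$. For large $m$ this forces $v(h_0)=0$. Hence $c_X(v)\supseteq c_X(\nu)$ and $v(g)\leq\nu(g)$. Both valuations vanish on the units at the generic point of $c_X(\nu)$, so the case of a function regular at that point follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
If all $m_j$ are zero, both sides vanish. Otherwise, let $C$ be the closure of an irreducible component of $\bigcap_j\cont^{m_j}(Y_j)$. It does not dominate $X$, and $\ord_C(Y_j)=m_j$. Zhu's theorem and Theorem \ref{thmA} give the inequality.

When the minimum is finite, it is attained at a vertex $v$ of one of the polyhedra $\{u\geq0\mid v_u(Y_j)=m_j\text{ for all }j\}$. By Cramer's rule, $v$ has integer weights if the $m_j$ are divisible by a suitable fixed integer. It is then divisorial, and Zhu's theorem gives a cylinder $C$ with $\ord_C=v$ and $\codim C=a(v)$. A dense open subcylinder of $C$ lies in $\bigcap_j\cont^{m_j}(Y_j)$, which proves equality.
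\end{proof}

\section{Thresholds and dimensions of jet schemes}
In this section $k$ is perfect, of any characteristic. We begin with a finite set of test divisors, valid for all real coefficients at once.

\begin{corollary}\label{test}
For $(X,\Delta)$ and $Y_1,\dots,Y_r$ as in Theorem \ref{thmA}, there is a finite set $\mathcal E$ of divisors over $X$ with the following property. Let $x\in X$, $0\neq g\in\cO_{X,x}$ and $c_1,\dots,c_r\in\RR$. If
$$\ord_E(g)+a(\ord_E)\geq\sum_jc_j\ord_E(Y_j)$$
holds for all $E\in\mathcal E$ whose center contains $x$, then it holds for all divisors over $X$ whose center contains $x$. The same is true for the strict inequality.
\end{corollary}

\begin{proof}
Add to the list a subscheme $Y_0$ whose support is the union of the singular locus and the support of $\Delta$. Let $\mathcal E$ be the set of edges of the cones in Theorem \ref{thmA}. Given $E$ with $x\in c_X(E)$, let $v=v_u$ be the valuation attached to $\ord_E$ and $g$. The edges $E_i$ with $u_i>0$ have centers containing $x$, and $v(g)\geq\sum_iu_i\ord_{E_i}(g)$. The other terms are linear in $u$. So the inequality passes from the edges to $v$, and from $v$ to $E$.

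Strictness is preserved if $u\neq0$. If $u=0$, then $\ord_E(Y_j)=0$ for $0\leq j\leq r$. Hence $a(\ord_E)>0$, and the strict inequality holds as well.
\end{proof}

Thus $\mathcal E$ determines the valuatively defined multiplier ideals of $(X,\Delta+\sum c_jY_j)$ for all real $c_j$. In particular, their jumping walls lie on a locally finite family of rational hyperplanes. For smooth $X$ and a nonempty proper closed subscheme $Y$, Zhu's theorem now gives
$$\inf_C\frac{\codim C+\ord_C(Z)}{\ord_C(Y)}=\min_{E\in\mathcal E}\frac{a(\ord_E)+\ord_E(Z)}{\ord_E(Y)}$$
for every proper closed subscheme $Z$, with $\mathcal E$ independent of $Z$.

We next describe the sequence whose infimum is the log canonical threshold.

\begin{corollary}
Let $Y$ be a nonempty proper closed subscheme of a smooth variety $X$. There is an integer $b>0$ such that
$$\codim(Y_{m+b},X_{m+b})=\codim(Y_m,X_m)+b\cdot\lct(X,Y)$$
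for all large $m$. Moreover, $\codim(Y_m,X_m)=(m+1)\lct(X,Y)$ whenever $b$ divides $m+1$.
\end{corollary}

\begin{proof}
Put $c(m)=\codim(Y_{m-1},X_{m-1})$ and $\ell=\lct(X,Y)$. For a closed point $x\in Y$, let $c_x(m)$ be the local codimension at the constant jet at $x$, and let $\ell_x$ be the log canonical threshold at $x$. Each component of $Y_{m-1}$ is invariant under rescaling the parameter. So its image in $Y$ is closed, and it contains the constant jets over that image. Hence $c(m)=\min_xc_x(m)$, and Zhu's theorem gives $c_x(m)\geq m\ell_x$.

By Corollary \ref{test}, each $\ell_x$ is computed by some $E\in\mathcal E$ whose center contains $x$. In particular, $\ell_x$ takes finitely many values. Let $b$ be a common multiple of the nonzero numbers $\ord_E(Y)$, for $E\in\mathcal E$. The cylinder attached to $(b/\ord_E(Y))\ord_E$ shows that $c_x(b)=b\ell_x$.

We now let two points collide, as in the factorization structure on arc spaces \cite{KV}. Replace $Y$ by an affine neighborhood of $x$, and consider the scheme over $\Spec k[s]$ that parametrizes maps
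$$\Spec k[s,t]/(t^m(t-s)^{m'})\longrightarrow Y.$$
Its fiber is $Y_{m+m'-1}$ for $s=0$, and $Y_{m-1}\times Y_{m'-1}$ for $s\neq0$. Upper semicontinuity of the local fiber dimension, along the constant maps to $x$, gives
$$c_x(m+m')\leq c_x(m)+c_x(m').$$
Taking $x$ with $\ell_x=\ell$, we get $c(jb)=jb\ell$ for all $j\geq1$. This is the second assertion.

Since $c$ is nondecreasing, $c(m)\leq(m+b)\ell$. So for large $m$, any $x$ with $c_x(m)=c(m)$ has $\ell_x=\ell$, and therefore $c(m+b)\leq c(m)+b\ell$. The numbers $c(m)-m\ell\in\frac1b\ZZ_{\geq0}$ are thus eventually nonincreasing on each residue class modulo $b$. Hence they are eventually constant on each class.
\end{proof}

\begin{remark}
A log resolution gives two further facts that we have not proved. First, every irreducible component of every contact locus then comes from one of finitely many cones. Second, the codimension in Theorem \ref{thmB} is then a minimum over integer weights for all $m_j$, with no divisibility condition. Our argument replaces a valuation by another one, which may have fractional weights. It does not show that the original valuation is centered on one of our charts, and it does not give local uniformization.
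\end{remark}

\end{document}
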